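# Screening and Markov Properties for the Subcritical Sine-Gordon Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** The sine-Gordon model is a Euclidean quantum field theory with a local action, but its Markov property has remained open for $\beta^2\ge4\pi$, where the interaction no longer defines a density with respect to the free field. We prove this property in the whole subcritical range $\beta^2<8\pi$. Every continuum limit of the massive lattice model, on a torus or the plane and at any real activity, is Markov with respect to all bounded open sets. If the activity is nonnegative or small, it is Markov with respect to all open subsets of the plane. It follows that the Osterwalder–Schrader Hilbert space is the $L^2$-space of the germ of the field along a line. The proof observes the lattice field through white noise. We show that a strong observation screens the two sides of a boundary from each other, and that its information survives the continuum limit.

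## 1 Introduction

Euclidean quantum fields are random distributions described by a local action. The probabilistic expression of this locality is the *Markov property*: the fields inside and outside a region are independent given the field near its boundary. Nelson (1973a) based his reconstruction of relativistic fields on it. It is immediate on a lattice but hard to verify in the continuum, because weak limits do not preserve conditional independence.

Markov properties are known for several models. The free field was treated by Nelson (1973b), and two-dimensional interacting fields by Newman (1973). The *global* property, which allows unbounded regions, was proved for weak trigonometric interactions by Albeverio and Høegh-Krohn (1979) and for weak polynomial interactions by Albeverio et al. (1989). These works need the interaction in a bounded region to be a random variable under the free field. Beyond that setting, Barashkov and Gunaratnam (2025) treat $\varphi^4_3$ across flat sections of cylinders and tori.

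For the sine-Gordon model that condition fails once $\beta^2\ge4\pi$. Ultraviolet stability and constructions up to $8\pi$ are due to Benfatto et al. (1982), Nicolò et al. (1986), Dimock and Hurd (2000), Pelaič (2025) and Bonnefont et al. (2026). Below $6\pi$, Bauerschmidt and Hofstetter (2022) prove convergence of the lattice model on a torus. Gubinelli and Meyer (2024) prove singularity with respect to the free field for $4\pi\le\beta^2<6\pi$, and list domain Markov properties among the questions left for future work. Log-Sobolev inequalities were obtained by Bauerschmidt and Bodineau (2021) below $6\pi$ and by Radu (2026) below $8\pi$. To our knowledge, no Markov property has been proved for any $\beta^2\ge4\pi$ at nonzero activity.

Limits in total variation do preserve conditional independence (Lauritzen, 2024), and Boeken and Mooij (2026) use this to pass from Euler schemes to stochastic differential equations. Lattice fields do not converge in total variation. We therefore apply a quantitative form of this principle to *noisy observations* of the field, as in stochastic localisation (Eldan, 2013; El Alaoui and Montanari, 2022).

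### 1.1 Contributions

For every $\beta^2<8\pi$ we obtain the following.

1. *Decay of correlations.* At large mass, covariances decay exponentially, uniformly in the mesh, the volume and the external field (Theorem 3.1, Corollary 3.2).
2. *Screening.* A strong observation on a separating set makes observations beyond that set nearly useless (Theorem 4.2).
3. *Passage to the limit.* Prediction errors in the continuum are limits of prediction errors from noisy lattice observations (Theorem 4.3).
4. *Markov properties.* The field is Markov for bounded open sets at every activity (Theorem 5.1), and for all open sets at nonnegative or small activity (Theorem 5.3).
5. *Hilbert space.* In the latter case the Hamiltonian generates a Markov semigroup on an $L^2$-space (Corollary 5.4).

The two Markov theorems are proved in the main text, and the remaining proofs are in the appendix.

### 1.2 Example: the massive Schwinger model

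**Example 1.1.** At $\beta^2=4\pi$ the model is the bosonic form of two-dimensional quantum electrodynamics with a massive fermion (Fröhlich and Seiler, 1976). Write $\kappa=\beta^2/4\pi$. At second order in the activity, the interaction produces the dipole term
$$\iint_{|x-y|\le1}|x-y|^{-2\kappa}\cos\big(\beta(\varphi(x)-\varphi(y))\big)\,dx\,dy .$$
This diverges for $\kappa\ge1$, so the usual argument, which factorises a density into an inside and an outside part, is unavailable. However, its second derivative in a direction $f$ is at most $\beta^2\iint_{|x-y|\le1}|x-y|^{-2\kappa}(f(x)-f(y))^2$ in absolute value, whatever $\varphi$ is. For $\kappa<2$ this is controlled by a Sobolev norm of order $\kappa/2<1$, and we shall measure Hessians in that norm.

## 2 The sine-Gordon field

Fix $\kappa=\beta^2/4\pi\in(0,2)$, a mass $m>0$ and an activity $z\in\mathbb R$. Let $\Lambda=(\varepsilon\mathbb Z/\ell\mathbb Z)^2$, where $\ell\ge1$ and $\ell/\varepsilon\ge4$ is an even integer. We write $\langle f,g\rangle=\varepsilon^2\sum_xf(x)g(x)$, with norm $\|\cdot\|$, and $\delta_x=\varepsilon^{-2}1_{\{x\}}$. The lattice gradient and Laplacian are $\nabla$ and $\Delta$, while $D$ denotes differentiation in the field. The *lattice model* is
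$$\mu(d\varphi)\propto e^{-\frac12\langle\varphi,(m^2-\Delta)\varphi\rangle-V(\varphi)}d\varphi,\qquad V(\varphi)=-z\varepsilon^{-\kappa}\langle1,\cos\beta\varphi\rangle .$$
We regard $\varphi$ as a periodic function that is constant on the $\varepsilon$-square around each site, and put $\varphi(f)=\int\varphi f$.

**Definition 2.1 (Sine-Gordon field).** Let $\mathbb X$ be a torus of side $\ell$, or $\mathbb R^2$. A law $\nu$ on $\mathcal D'(\mathbb X)$ is a *sine-Gordon field* if it is the limit in finite-dimensional distributions of lattice models $\mu_n$ with $\varepsilon_n\to0$, and with $\ell_n=\ell$ or $\ell_n\to\infty$ respectively.

Unbounded sets will require a condition on the activity, in which $c_0$ is the constant of Theorem 3.1.

**Assumption 2.2.** Either $z\ge0$ or $|z|\le c_0m^{2-\kappa}$.

**Lemma 2.3.**

(i) There is $c=c(\beta,m)$ such that $\mathbb E_\mu e^{\varphi(f)/2}\le e^{c\int|f|}$ whenever $|f|\le1$. In particular, sine-Gordon fields exist.

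(ii) Under Assumption 2.2, if $m\ell\ge1$, then $\mathbb E_\mu e^{\langle f,\varphi\rangle}\le e^{\|f\|^2/m^2}$ for all $f$.

For open $U$, let $\mathcal F(U)$ be the completed $\sigma$-algebra generated by $\varphi(f)$, $f\in C_c^\infty(U)$. Let $E^\delta$ be the open $\delta$-neighbourhood of a set $E$. We use the following notion (cf. Rozanov, 1982).

**Definition 2.4 (Markov property).** The law $\nu$ is *Markov with respect to* an open set $O$ if
$$\mathcal F(O^\delta)\perp\!\!\!\perp\mathcal F((O^c)^\delta)\mid\mathcal F((\partial O)^\delta)\qquad\text{for every }\delta>0 .$$

By reverse martingale convergence, the same relation then holds for the germ $\sigma$-algebras obtained by intersecting over $\delta$. For bounded $O$ this germ relation is Nelson's Markov property.

## 3 Decay of correlations in an arbitrary external field

For $t>0$ put $C_t=(t-\Delta)^{-1}$, and let $\mathbf E_\Gamma$ average over $\zeta\sim N(0,\Gamma)$. Define
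$$V_t(\psi)=-\log\mathbf E_{C_t}e^{-V(\psi+\zeta)},\qquad H_t=D^2V_t,\qquad\Phi_t(\psi)=\psi-C_tDV_t(\psi).$$
Let $\mu_{t,h}$ be the lattice model with $m^2$ replaced by $t$, tilted by $e^{\langle h,\varphi\rangle}$. Up to a constant, its log-partition function is $\frac12\langle h,C_th\rangle-V_t(C_th)$. Its mean is therefore $\Phi_t(C_th)$ and its covariance is
$$K_t(h)=C_t-C_tH_t(C_th)C_t.\tag{1}$$

Put $s=\kappa/2\in(0,1)$, $J_t=1-\Delta/t$ and $\|f\|_t=\|J_t^{s/2}f\|$. Call $\omega:\Lambda\to\mathbb R$ a *$t$-weight* if it changes by at most $\frac14\min(\varepsilon\sqrt t,1)$ along each edge. For an operator $M$ define
$$[M]_t=\sup\big\{|\langle e^\omega f,Me^{-\omega}g\rangle|:\ \|f\|_t,\|g\|_t\le1,\ \omega\text{ a $t$-weight}\big\},$$
and set $N_t=\sup_\psi[H_t(\psi)]_t$. In this section and Appendix B, the constants implied by $\lesssim$ depend only on $\beta$.

**Theorem 3.1.** There is $c_0=c_0(\beta)>0$ such that, if $t\ell^2\ge1$ and $|z|\le c_0t^{1-\kappa/2}$, then $N_t\lesssim|z|t^{\kappa/2}$ and $N_t\le t$.

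For any fixed $z$ the hypothesis holds once $t$ is large.

The closest earlier result is that of Radu (2026), who proves a weighted Hessian bound, uniform in the field, for a potential smoothed by the heat kernel. Our induction shares with Radu's the use of a large scale ratio, of Gaussian damping of periodic terms, and of a difference identity for matrices with small row sums. The use of differences goes back to the dipole estimate of Bauerschmidt and Bodineau (2021). White-noise observations require the resolvent $C_t$ and test functions with less than one derivative, so we give a complete proof in that setting.

**Corollary 3.2.** Under the hypotheses of Theorem 3.1, for every $h$:

(i) $K_t(h)\le2C_t$ as quadratic forms.

Suppose also that $100\ell^{-2}\le t\le\varepsilon^{-2}$, and that $f,g$ are supported within distance $t^{-1/2}$ of sites $x,y$ respectively. Then:

(ii) $\|e^\omega C_tf\|_t+\|e^\omega K_t(h)f\|_t\lesssim e^{\omega(x)}\|C_tf\|_t$ for every $t$-weight $\omega$.

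(iii) If $\sqrt t|x-y|\ge20$, then $|\langle f,K_t(h)g\rangle|\lesssim te^{-\sqrt t|x-y|/4}\|C_tf\|_t\|C_tg\|_t$.

## 4 Noisy observations

**Definition 4.1 (Observation).** Let $\varphi\sim\mu$, and let $(W_x)_{x\in\Lambda}$ be independent standard Brownian motions, independent of $\varphi$. For a *profile* $\tau:\Lambda\to[0,\infty)$ put
$$Y^\tau(x)=\tau(x)\varphi(x)+\varepsilon^{-1}W_x(\tau(x)),\qquad\mathcal Y^\tau=\sigma(Y^{\tau'}:\tau'\le\tau).$$

By Bayes' formula, the law of $\varphi$ given $\mathcal Y^\tau$ is proportional to $e^{\langle Y^\tau,\varphi\rangle-\frac12\langle\varphi,\tau\varphi\rangle}\mu(d\varphi)$. For a constant profile $t$ this law is $\mu_{t+m^2,Y^t}$, to which Section 3 applies.

A *cylinder function* is a variable $u=F(\varphi(f_1),\dots,\varphi(f_k))$ with $f_i\in C_c^\infty(\mathbb X)$, $F$ Lipschitz and $|F|\le1$. Its support is the union of the supports of the $f_i$. From now on, implied constants may also depend on $m$, $z$ and $u$, but never on the lattice.

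The *prediction error* is $e(u\mid\mathcal G)=\mathbb E(u-\mathbb E[u\mid\mathcal G])^2$, which decreases as $\mathcal G$ grows. We write $e_n(u\mid\tau)$ for $e(u\mid\mathcal Y^\tau)$ under $\mu_n$. The prediction error is an infimum over predictors, so for variables bounded by one,
$$|e(u\mid\mathcal G)-e(u'\mid\mathcal G)|\le2\|u-u'\|_{L^2},\qquad|e(u\mid X)-e(u'\mid X')|\le4d_{TV}\big((u,X),(u',X')\big).\tag{2}$$
Moreover, a cylinder function can almost be read off from a strong observation:
$$u_t:=F\big(Y^t(f_1)/t,\dots,Y^t(f_k)/t\big)\quad\text{satisfies}\quad\|u-u_t\|_{L^2}\lesssim t^{-1/2}.\tag{3}$$

**Theorem 4.2 (Screening).** Let $A,S,B$ partition the lattice of $\mu_n$, with $\operatorname{dist}(A,B)\ge\delta$ and $A$ contained in a ball of radius $R\ge1$. Let the cylinder function $u$ depend only on the sites in $A\cup S$. If $t\ge t_0(\delta,\beta,m,z)$ and $\varepsilon_n^2(t+m^2)\le1$, then
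$$e_n(u\mid t1_S)-e_n(u\mid t1_{S\cup B})\lesssim t^{-1/2}+R^2t^3e^{-\delta\sqrt t/8}.$$

Weak limits can lose information. For example, $X/n$ determines $X$ for each $n$, while its limit does not. The next result excludes such a loss for observations of bounded strength.

**Theorem 4.3.** Let $\mu_n\to\nu$ as in Definition 2.1. For every open $U$ and every cylinder function $u$,
$$e(u\mid\mathcal F(U))=\inf_{t,S}\liminf_ne_n(u\mid t1_S)=\inf_{t,S}\limsup_ne_n(u\mid t1_S).$$
Here the left side is computed under $\nu$, and the infima run over $t>0$ and compact $S\subset U$.

## 5 Markov properties

Let $O$ be open and $U=(\partial O)^\delta$, so that $O^\delta=O\cup U$ and $(O^c)^\delta=O^c\cup U$. To verify Definition 2.4 it suffices to show that
$$e(u\mid\mathcal F(U))\le e(u\mid\mathcal F(O^c\cup U))\tag{4}$$
for all cylinder functions $u$ supported in $O$. Indeed, (4) forces the two conditional expectations to agree. Such $u$ span a dense subspace of $L^2(\mathcal F(O))$, and $\mathcal F(O\cup U)=\mathcal F(O)\vee\mathcal F(U)$ by a partition of unity.

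### 5.1 A Markov property for bounded sets

**Theorem 5.1.** Let $\beta^2<8\pi$, $m>0$ and $z\in\mathbb R$. Every sine-Gordon field, on a torus or the plane, is Markov with respect to every bounded open set.

*Proof.* Fix $t_1>0$ and a compact set $S_1\subset O^c\cup U$, and put
$$S=\{x:\operatorname{dist}(x,\partial O)\le\delta/2\}\cup(S_1\cap\bar O).\tag{5}$$
This is a compact subset of $U$. The sets $A=O\setminus S$ and $B=O^c\setminus S$ are at distance at least $\delta$, and $S_1\subset S\cup B$. Theorems 4.3 and 4.2 give, as $t\to\infty$,
$$e(u\mid\mathcal F(U))\le\liminf_ne_n(u\mid t1_S)\le\limsup_ne_n(u\mid t_11_{S_1})+o(1).$$
Taking the infimum over $t_1$ and $S_1$ and using Theorem 4.3 again yields (4). ∎

### 5.2 A global Markov property

Even on a lattice, the Markov property for bounded sets does not imply the global one (Kessler, 1985). For monotone lattice systems this gap can be closed by correlation inequalities (Föllmer, 1980; Goldstein, 1980). We use monotonicity to show that observing a distant annulus adds little information. Write $\square_r=[-r,r]^2$ and $\mathbb A_r=\square_{r+1}\setminus\square_r$.

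**Lemma 5.2.** Let Assumption 2.2 hold, let $\mathbb X=\mathbb R^2$ and let $u$ be a cylinder function. For $R\in\mathbb N$, $t\ge t_0(\beta,m,z)$ and all large $n$, there is an integer $r\in[R,2R)$ such that, for every set $S$ of sites,
$$e_n(u\mid t1_S)-e_n(u\mid t1_{S\cup\mathbb A_r})\lesssim t^{7/3}R^{-1/3}.$$

**Theorem 5.3.** Let $\beta^2<8\pi$ and $m>0$, and let Assumption 2.2 hold. Every sine-Gordon field on $\mathbb R^2$ is Markov with respect to every open set.

*Proof.* Choose $t_1$, $S_1$ and $S$ as in (5). Now $S\subset U$ is closed but may be unbounded. Take $R$ so large that $S_1$ and the support of $u$ lie in the interior of $\square_R$. Put $t=(\log R)^3$ and take $r$ from Lemma 5.2.

Apply Theorem 4.2 with separating set $(S\cap\square_r)\cup\mathbb A_r$, with $A=(O\cap\square_r)\setminus S$, and with $B$ the remaining sites. Then $\operatorname{dist}(A,B)\ge\min(\delta,1)$ and $S_1\cap A=\emptyset$. The errors in Lemma 5.2 and Theorem 4.2 both vanish as $R\to\infty$, so for large $n$,
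$$e_n(u\mid t1_{S\cap\square_{2R}})\le e_n(u\mid t1_{S\cap\square_r})\le e_n(u\mid t1_{(S\cap\square_r)\cup\mathbb A_r})+o_R(1)\le e_n(u\mid t_11_{S_1})+o_R(1).$$
The set $S\cap\square_{2R}$ is compact in $U$. Let $n\to\infty$ and then $R\to\infty$, and conclude (4) from Theorem 4.3 as before. ∎

Let $\Theta$ be reflection in the line $\{x_1=0\}$ and $\mathsf T_a$ translation by $(a,0)$. Put $\mathcal G=\bigcap_\delta\mathcal F(\{|x_1|<\delta\})$ and $\mathbb E_0=\mathbb E[\,\cdot\mid\mathcal G]$.

**Corollary 5.4.** In the setting of Theorem 5.3, $\mathbb E[(\Theta u)v]=\mathbb E[\mathbb E_0u\,\mathbb E_0v]$ for all $u,v\in L^2(\mathcal F(\{x_1>0\}))$. The map $\mathbb E_0$ identifies the Osterwalder–Schrader Hilbert space with $L^2(\mathcal G)$, and the semigroup of the Hamiltonian with the Markov semigroup $\mathbb E_0\mathsf T_a$.

**Example 5.5.** In Example 1.1, the condition $z\ge0$ corresponds to vacuum angle zero and an arbitrary fermion mass. Theorem 5.3 and Corollary 5.4 thus apply to the massive Schwinger model with no smallness condition.

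## 6 Discussion

The divergences that appear from $\beta^2=4\pi$ onwards do not destroy the locality of the sine-Gordon field. Our argument needs no construction of the model with boundary conditions, and hence no regularity of the boundary. Its only ultraviolet input is Theorem 3.1.

### 6.1 Limitations and open problems

The results hold for every lattice limit, and we do not prove that this limit is unique. We condition on $\delta$-neighbourhoods of the boundary and on their germ. For unbounded boundaries, Nelson's original formulation also admits neighbourhoods whose width shrinks at infinity, and we do not treat those. Nor do we show that $\mathcal G$ is generated by the time-zero fields. The global property at large negative activity remains open. So does the massless model, for which Lemma 2.3 would need a substitute.

## Appendix A Proofs of Section 2

We use the FKG inequality (Fortuin et al., 1971; Preston, 1974) in the following form. Under any probability density proportional to $e^{\frac12\langle\varphi,\Delta\varphi\rangle}\prod_xw_x(\varphi(x))$ with $w_x>0$, increasing square-integrable functions have nonnegative covariance.

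**Proof of Lemma 2.3.** (i) Choose $c\in\frac{2\pi}\beta\mathbb N$ with $m^2c\ge1$. Tilting $\mu$ by the constant field $m^2c$ translates it by $c$, so the tilted mean is $c$. For $0\le f\le1$ and $\theta\in[0,1]$, FKG then shows that the mean of $\mu_{m^2,\theta f}$ is at most $c$ at every site. Integrating over $\theta$ gives $\log\mathbb Ee^{\varphi(f)}\le c\int f$. Signed $f$ follow from the symmetry $\varphi\mapsto-\varphi$ and Cauchy–Schwarz. This bound gives tightness in $H^{-2}_{\rm loc}$.

(ii) For $z\ge0$ we use the Gaussian domination argument of Fröhlich and Park (1978). Expanding the exponential writes $e^{-V_{m^2}(\psi)}$ as a positive combination of characters, so it is maximal at $\psi=0$. Hence $\mathbb Ee^{\langle f,\varphi\rangle}\le e^{\langle f,C_{m^2}f\rangle/2}$. For small $|z|$, apply Corollary 3.2(i) with $t=m^2$. ∎

## Appendix B Proofs of Section 3

We allow $t=\infty$, with $C_\infty=0$, $J_\infty=1$ and $V_\infty=V$. The following facts hold for $t\ell^2\ge1$.

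**(a)** $[M]_t\le[M]_T$ for $t\le T$. Multiplication by a function $g$ satisfies $[g]_t\le\sup|g|$.

**(b)** If $|\chi|\lesssim1$ and $|\nabla\chi|\lesssim\sqrt t$, then $\|\chi f\|_t\lesssim\|f\|_t$. This follows by interpolation between $s=0$ and $s=1$.

**(c)** For a $t$-weight $\omega$,
$$\langle e^\omega f,-\Delta e^{-\omega}f\rangle=\sum_{\text{edges }xy}\big[(f(x)-f(y))^2-2(\cosh(\omega(x)-\omega(y))-1)f(x)f(y)\big]\ge\|\nabla f\|^2-\tfrac t4\|f\|^2 .$$
This gives the Combes–Thomas bound $\|J_t^{1/2}e^\omega C_te^{-\omega}J_t^{1/2}\|\le2/t$. Hence $[MC_t^kM']_t\le(2/t)^k[M]_t[M']_t$ for $k=1,2$.

**(d)** Since $s<1$, summing over Fourier modes gives $\ell^{-2}\sum_pJ_t(p)^{s-2}\lesssim t$. Thus $\|C_t\delta_x\|^2\le\|C_t\delta_x\|_t^2\lesssim1/t$. Also $\|C_tf\|_t\le\|f\|/t$.

**(e)** Put $z_t=z\varepsilon^{-\kappa}e^{-\beta^2\langle\delta_0,C_t\delta_0\rangle/2}$. Then $|z_t|$ increases in $t$, and $|z_t|\le a_t:=|z|t^{\kappa/2}$. Indeed, the torus Green function dominates that of $\varepsilon\mathbb Z^2$, so
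$$\langle\delta_0,C_t\delta_0\rangle\ge\int_{|p|\le\pi/\varepsilon}\frac{dp}{4\pi^2(|p|^2+t)}\ge\frac1{4\pi}\log\frac1{\varepsilon^2t}.$$

### B.1 One step of the flow

For $t<T$ define the Markov operator
$$P_{t,T}F(\psi)=e^{V_t(\psi)}\mathbf E_{C_t-C_T}\big[(e^{-V_T}F)(\psi+\zeta)\big],$$
and put $\mathcal L=\partial_u+\frac12\operatorname{tr}(C_u^2D^2)-\langle DV_u,C_u^2D\,\cdot\,\rangle$. Differentiating the Gaussian convolutions gives the Polchinski identities (cf. Bauerschmidt and Bodineau, 2021, Section 2):
$$\mathcal L(DV_u)=0,\qquad P_{t,T}F_T-F_t=\int_t^TP_{t,u}(\mathcal LF_u)\,du.\tag{6}$$
On a fixed lattice, the families $F_u$ to which we apply the second identity have bounded derivatives and converge uniformly as $u\to\infty$. So $T=\infty$ is allowed.

Let $H_t^0$ be multiplication by $\beta^2z_t\cos\beta\Phi_t$, and put $R_t=H_t-H_t^0$. Note that $R_\infty=0$.

**Lemma B.1.** If $t<T\le\infty$ and $N_T\le t/8$, then $[R_t-P_{t,T}R_T]_t\lesssim(N_T+|z_T|)N_T/t$ at every $\psi$.

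*Proof.* Differentiating $\mathcal L(DV_u)=0$ gives $\mathcal LH_u=H_uC_u^2H_u$. By (6), (a) and (c),
$$N_u\le N_T+4\int_u^TN_w^2w^{-2}dw .$$
Comparison with the corresponding differential equation gives $N_u\le N_T/(1-4N_T/u)\le2N_T$ on $[t,T]$. Hence $[\mathcal LH_u]_t\lesssim N_T^2u^{-2}$.

Next, $\mathcal L\Phi_u=0$, $D\Phi_u=1-C_uH_u$ and $\partial_uz_u=\frac{\beta^2}2\|C_u\delta_x\|^2z_u$. The chain rule gives
$$\mathcal LH_u^0(x)=\tfrac{\beta^2}2\big(\|C_u\delta_x\|^2-\|C_u\delta_x-C_uH_uC_u\delta_x\|^2\big)H_u^0(x).$$
By (d), $\|C_uH_uC_u\delta_x\|\lesssim N_uu^{-3/2}$, so $|\mathcal LH_u^0(x)|\lesssim|z_T|N_Tu^{-2}$. Now apply (6) to $R_u$. ∎

### B.2 Contraction of the remainder

Let $T=L^2t\le\varepsilon^{-2}$ with $L$ large, and put $\varrho=T^{-1/2}$. Implied constants do not depend on $L$.

Take a square grid on the torus with spacing in $[\varrho/2,\varrho]$ and graph distance $|i-j|$. Let $(\chi_i)$ be its partition of unity by tent functions, and let $B_i$ be the set of sites in the square of side $8\varrho$ centred at $i$. Using the weight $\sqrt T|\cdot-i|/4$ and (b), we obtain, for $f,g$ supported in $B_i,B_j$,
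$$|\langle f,Mg\rangle|\lesssim e^{-c|i-j|}[M]_T\|f\|_T\|g\|_T.\tag{7}$$
Suppose that $|w|\lesssim1$, $|\nabla w|\lesssim1/\varrho$, and $w=0$ at distance less than $d\varrho$ from $i$, where $d\ge0$. Since $\|\chi_jw\|_T\lesssim\varrho$, summing (7) gives
$$|\langle f,Mw\rangle|\lesssim e^{-c'd}\varrho[M]_T\|f\|_T.\tag{8}$$

**Lemma B.2.** Let $M$ be symmetric. Suppose that $|\langle f,M1\rangle|\le\eta\varrho\|f\|_T$ whenever $f$ is supported in some $B_i$. Then $[M]_t\lesssim L^{-\kappa}[M]_T+\eta$.

*Proof.* Let $\omega$ be a $t$-weight, with value $\omega_i$ at some site of $B_i$. Put $F=e^\omega f$ and $G=e^{-\omega}g$, where $\|f\|_t,\|g\|_t\le1$. Let $F_i$ be the mean of $F$ on $B_i$, and set
$$F_i'=\chi_i(F-F_i),\qquad d_i(F)=\|F_i'\|_T+\varrho\sum_{j\sim i}|F_i-F_j| .$$
We claim that
$$\sum_ie^{-2\omega_i}d_i(F)^2\lesssim L^{-2s},\qquad\sum_ie^{-2\omega_i}\varrho^2F_i^2\lesssim1,\tag{9}$$
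and likewise for $G$ with $-\omega$. The second bound is immediate, and so is the first when $s=0$. When $s=1$, the Poincaré inequality on the $B_i$ bounds the first sum by a multiple of
$$\varrho^2(\|\nabla f\|^2+t\|f\|^2)=L^{-2}\|J_t^{1/2}f\|^2 .$$
Interpolating the linear map $f\mapsto\big(e^{-\omega_i}F_i',\,e^{-\omega_i}\varrho(F_i-F_j)\big)_{i,\,j\sim i}$ proves (9).

Expanding $F=\sum_i(F_i'+F_i\chi_i)$, and $G$ likewise, and using the symmetry of $M$ gives
$$\begin{aligned}\langle F,MG\rangle={}&\sum_{i,j}\Big[\langle F_i',MG_j'\rangle+(G_j-G_i)\langle F_i',M\chi_j\rangle+(F_i-F_j)\langle\chi_i,MG_j'\rangle\\&\qquad-\tfrac12(F_i-F_j)(G_i-G_j)\langle\chi_i,M\chi_j\rangle\Big]+\sum_i\langle G_iF_i'+F_iG_i'+F_iG_i\chi_i,M1\rangle.\end{aligned}$$
The last sum is $O(\eta)$ by the hypothesis and (9). In the double sum, use (7) and $\varrho|F_i-F_j|\le\sum_{k:|k-i|\le|i-j|}d_k(F)$. This bounds it by a multiple of
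$$[M]_T\sum_{k,l}e^{-c''|k-l|}d_k(F)d_l(G).$$
Since $|\omega_k-\omega_l|\lesssim(1+|k-l|)/L$, Schur's test and (9) show that this is $O(L^{-2s}[M]_T)$ for large $L$. Finally, $2s=\kappa$. ∎

Fix $\gamma$ with $\max(0,2\kappa-2)<\gamma<\kappa$. This is possible because $\kappa<2$.

**Lemma B.3.** Let $Q:\mathbb R^\Lambda\to\mathbb R^\Lambda$ be $C^1$, with $Q(\psi+\frac{2\pi}\beta1)=Q(\psi)$ and $[DQ]_T\le q$ everywhere. If $N_T\le L^{-3}t$ and $f$ is supported in $B_i$, then at every $\psi$,
$$|\langle f,(P_{t,T}DQ)1\rangle|\lesssim L^{-\gamma}q\varrho\|f\|_T .$$

*Proof.* Normalise so that $q\varrho\|f\|_T=1$.

*Step 1: A locally constant direction.* As $\kappa/\gamma>1$, we can choose $\alpha>0$ and a smooth $\Psi:\mathbb R\to[0,1]$ with $\Psi=1$ on $(-\infty,\alpha]$, $\Psi=0$ on $[1-\alpha,\infty)$ and $\int\Psi'^2<\kappa/\gamma$. Put
$$g(x)=\Psi\big(\log(|x-i|/\varrho)/\log L\big).$$
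Then $g=1$ within distance $L^\alpha\varrho$ of $i$. By (8), we may replace the vector $1$ in the claim by $g$, at a cost $O(e^{-c'L^\alpha})$.

Since $\varepsilon\le\varrho$, a Riemann sum gives $\|\nabla g\|^2=(2\pi\int\Psi'^2+o(1))/\log L$ as $L\to\infty$, uniformly in the lattice. Also $t\|g\|^2+T^{-1}\|\Delta g\|^2\lesssim L^{-2\alpha}$. The covariance $\Gamma=C_t-C_T$ has inverse $(t-\Delta)(T-\Delta)/(T-t)$. Hence $v=\langle g,\Gamma^{-1}g\rangle^{-1}$ satisfies, for large $L$,
$$\gamma\log L\le\beta^2v/2\lesssim\log L .$$

*Step 2: The law along $g$.* Write $\zeta=\zeta^\perp+\sigma g$, where $\sigma=v\langle g,\Gamma^{-1}\zeta\rangle\sim N(0,v)$ is independent of $\zeta^\perp$ under $N(0,\Gamma)$. Condition on $\psi'=\psi+\zeta^\perp$. Under $P_{t,T}$ the conditional density of $\sigma$ is
$$p(\sigma)\propto\exp\big(-\sigma^2/2v-V_T(\psi'+\sigma g)\big).$$
The second derivative of $\sigma\mapsto V_T(\psi'+\sigma g)$ is at most $N_T\|g\|_T^2\lesssim N_T/t$ in absolute value. It is therefore bounded by $\theta/v$ with $\theta\lesssim L^{-2}$.

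Let $\sigma_*$ be the mode of $p$, and let $p_0$ be the density of $N(\sigma_*,v)$. Then $p\propto p_0e^{b}$ with $|b(\sigma)|\le\theta(\sigma-\sigma_*)^2/2v$, so $\int|p-p_0|\lesssim\theta$.

*Step 3: Periodicity.* Put
$$F(\sigma)=\langle f,Q(\psi'+\sigma g)\rangle,\qquad F_0(\sigma)=\langle f,Q(\psi'+\sigma_*g+(\sigma-\sigma_*)1)\rangle .$$
We must bound $\int F'p$. By (8), $|F'|+|F_0'|\lesssim1$ and $|F-F_0|\lesssim e^{-c'L^\alpha}|\sigma-\sigma_*|$. Replacing $p$ by $p_0$ costs $O(L^{-2})$. Gaussian integration by parts gives $|\int(F-F_0)'p_0|\lesssim e^{-c'L^\alpha}$. Finally, $F_0'$ has period $2\pi/\beta$ and mean zero, so its Fourier series gives
$$\Big|\int F_0'p_0\Big|\lesssim\sum_{k\ne0}e^{-k^2\beta^2v/2}\lesssim L^{-\gamma}.$$
Averaging over $\psi'$ proves the claim. ∎

### B.3 The induction and its consequences

**Proof of Theorem 3.1.** Put $r_t=\sup_\psi[R_t]_t$. We prove that $r_t\le ba_t^2/t$, choosing first $L$, then $b$, then $c_0$. The hypothesis says that $a_t/t\le c_0$, and it persists when $t$ increases. If $bc_0\le1$, the claimed bound gives $N_t\le(1+\beta^2)a_t$, which proves the theorem for small $c_0$.

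For $t\ge(L\varepsilon)^{-2}$ we have $N_\infty+|z_\infty|\lesssim|z|\varepsilon^{-\kappa}\le L^\kappa a_t$. For small $c_0$, Lemma B.1 with $T=\infty$ gives $r_t\lesssim L^{2\kappa}a_t^2/t$.

For smaller $t$, suppose the claim holds at $T=L^2t$. Then $N_T\lesssim a_T=L^\kappa a_t$, so $N_T\le L^{-3}t$ for small $c_0$. The map $Q=DV_T-\beta z_T\sin\beta\Phi_T$ has the periodicity required in Lemma B.3, and
$$DQ=R_T+H_T^0C_TH_T,\qquad[H_T^0C_TH_T]_T\lesssim a_T^2/T .$$
By Lemma B.3 and (8), the symmetric operator $M=P_{t,T}R_T$ satisfies the hypothesis of Lemma B.2 with $\eta\lesssim L^{-\gamma}r_T+a_T^2/T$. Also $[M]_T\le r_T$. Lemmas B.1 and B.2 now give a constant $c_1=c_1(\beta)$ such that
$$r_t\le c_1L^{-\gamma}r_T+c_1a_T^2/t\le\big(c_1L^{2\kappa-2-\gamma}b+c_1L^{2\kappa}\big)a_t^2/t .$$
Enlarge $c_1$ to cover the initial case. Choose $L$ with $c_1L^{2\kappa-2-\gamma}\le\frac12$, and put $b=2c_1L^{2\kappa}$. This closes the induction. ∎

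**Proof of Corollary 3.2.** Part (i) follows from (1), since $N_t\|C_tf\|_t^2\le(N_t/t)\langle f,C_tf\rangle$.

Let $\chi$ be a cutoff equal to one within distance $t^{-1/2}$ of $x$ and zero beyond $2t^{-1/2}$, with $|\nabla^k\chi|\lesssim t^{k/2}$ for $k\le2$. Applying $t-\Delta$ verifies that
$$C_tf=\chi C_tf+C_t\tilde f,\qquad\tilde f=(\Delta\chi-\chi\Delta)C_tf .$$
The commutator is antisymmetric, is supported within $3t^{-1/2}$ of $x$, and satisfies $\|(\Delta\chi-\chi\Delta)w\|\lesssim t\|J_t^{1/2}w\|$. By duality,
$$\|J_t^{-1/2}e^\omega\tilde f\|\lesssim te^{\omega(x)}\|C_tf\|.\tag{10}$$
Together with (b) and (c), this proves (ii) for $C_t$. The bound for $K_t(h)$ follows from (1), (c) and $N_t\le t$.

For (iii), define $\tilde g$ in the same way. As the two cutoffs are far apart, $\langle f,C_tg\rangle=\langle\tilde f,C_t\tilde g\rangle$. With $\omega=\sqrt t|\cdot-x|/4$, (10) and (c) bound this term as required. The remaining term of (1) is at most $N_t\|e^\omega C_tf\|_t\|e^{-\omega}C_tg\|_t$, to which (ii) applies. ∎

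## Appendix C Proofs of Section 4

Let $t$ be large, with $\bar t=t+m^2\le\varepsilon^{-2}$. Write $Y=Y^t$, and write $C$, $K$, $H$, $\|\cdot\|_*$ for the objects of Section 3 with parameter $\bar t$. Partition $\Lambda$ into cells $\Lambda_i$ using a square grid with spacing in $[\frac14\bar t^{-1/2},\frac12\bar t^{-1/2}]$. Since $\mu_{\bar t,0}$ is centred,
$$\bar\varphi:=\mathbb E[\varphi\mid Y]=\int_0^1K(\theta Y)Y\,d\theta.\tag{11}$$

**Lemma C.1.** Let $E$ be a subset of a cell, $y$ a site, and $\omega=-\sqrt{\bar t}|\cdot-y|/4$. The variables $\|C(1_EY)\|_*$, $\|e^\omega CY\|_*$ and $\|e^\omega\bar\varphi\|_*$ have $L^4$-norm $O(\sqrt t)$.

*Proof.* By Parseval's identity,
$$\|C(1_EY)\|_*^2=\bar t^{-2}\ell^{-2}\sum_pJ_{\bar t}(p)^{s-2}|Y(1_Ee^{ip\cdot})|^2 .$$
Lemma 2.3(i) gives $\|Y(1_Ee^{ip\cdot})\|_{L^4}\lesssim t$, so the first bound follows from (d) and Minkowski's inequality. For the others, split $Y=\sum_i1_{\Lambda_i}Y$, use (11) and Corollary 3.2(ii), and sum $e^\omega$ over the cells. ∎

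**Proof of Theorem 4.2.** The density of $Y$ is $p(y)\propto e^{-\|y\|^2/2t+w(y)}$, where $w$ is the log-partition function of $\mu_{\bar t,y}$. Thus $D^2w=K$.

Let $Y'$ be a conditionally independent copy of $Y$ given $Y_S$. Exchanging $Y_B$ and $Y_B'$ multiplies the joint density by $e^{-X}$, where $X$ is a mixed second difference of $w$:
$$X=\int_0^1\!\!\int_0^1\big\langle1_A(Y-Y'),K(h_{\theta,\theta'})1_B(Y-Y')\big\rangle\,d\theta\,d\theta',\qquad h_{\theta,\theta'}=Y'+(\theta1_A+\theta'1_B)(Y-Y').$$
Consequently,
$$d_{TV}\big((Y_A,Y_S,Y_B),(Y_A,Y_S,Y_B')\big)\le\mathbb E(1-e^{-X})_+\le\mathbb E|X| .$$

Split both arguments of $K$ over the cells. By Corollary 3.2(iii) and Lemma C.1, a pair of cells at distance $d$ contributes $O(t^2e^{-\sqrt t\,d/4})$ to $\mathbb E|X|$. At most $O(R^2t)$ cells meet $A$, so $\mathbb E|X|\lesssim R^2t^3e^{-\delta\sqrt t/8}$.

The variable $u_t$ in (3) is a function of $(Y_A,Y_S)$, so $e(u_t\mid Y_S,Y_B')=e(u_t\mid Y_S)$. The theorem follows from (2) and (3). ∎

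**Proof of Theorem 4.3.**

*Step 1: Upper bound.* Approximate $\mathbb E_\nu[u\mid\mathcal F(U)]$ in $L^2$ by a cylinder function $v$ supported in $U$. Then $\mathbb E_{\mu_n}(u-v)^2\to\mathbb E_\nu(u-v)^2$. If $S\subset U$ is a compact neighbourhood of the support of $v$, then $v_t$ is a function of $Y^{t1_S}$ for large $n$. By (3),
$$\inf_{t,S}\limsup_ne_n(u\mid t1_S)\le e(u\mid\mathcal F(U)).$$

*Step 2: A smooth observation.* Fix $t_1>0$ and a compact $S\subset U$. It remains to prove that $\liminf_ne_n(u\mid t_11_S)\ge e(u\mid\mathcal F(U))$.

Choose $\rho\in C_c^\infty(U)$ with $\rho^2=t_1$ near $S$. Put $Z=\rho\varphi+\xi$, where $\xi$ is an independent white noise on $\mathbb X$. Observing $Z$ is equivalent to observing with the profile $\tau$ given by the averages of $\rho^2$ over the $\varepsilon$-squares. Hence $e_n(u\mid t_11_S)\ge e(u\mid Z)$ for large $n$.

Let $Y=Y^t$ be an auxiliary observation with independent noise and with $t$ large. Constants may now depend on $\rho$.

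*Step 3: Replacing $\varphi$ by $\bar\varphi$.* Condition on $Y$, and let $\zeta,\zeta'$ be independent copies of $\varphi-\bar\varphi$. Corollary 3.2(i) gives $\mathbb Ee^{\langle f,\zeta\rangle}\le e^{\langle f,Cf\rangle}$. By the Cameron–Martin formula, the density of $Z$ with respect to the law of $\rho\bar\varphi+\xi$ has second moment $\mathbb Ee^{\langle\zeta,\tau\zeta'\rangle}$. With an independent $g\sim N(0,2C)$,
$$\mathbb Ee^{\langle\zeta,\tau\zeta'\rangle}\le\mathbb Ee^{\langle\tau\zeta,C\tau\zeta\rangle}=\mathbb Ee^{\langle\zeta,\tau g\rangle}\le\mathbb Ee^{\langle\tau g,C\tau g\rangle}=\det\big(1-4(C^{1/2}\tau C^{1/2})^2\big)^{-1/2}.$$
By (d), $\operatorname{tr}(\tau C\tau C)\le(\sup\tau)\langle1,\tau\rangle\|C\delta_0\|^2\lesssim1/t$. The second moment is therefore $1+O(1/t)$, and
$$d_{TV}\big((Y,Z),(Y,\rho\bar\varphi+\xi)\big)\lesssim t^{-1/2}.$$

*Step 4: Reduction to finitely many modes.* For fixed $t$, Lemma C.1 bounds $\bar\varphi$ locally in the lattice Sobolev norm of order $s>0$, in $L^4$ and uniformly in $n$. By the Kolmogorov–Riesz criterion, the laws of $\rho\bar\varphi$ are tight in $L^2(\mathbb X)$.

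Fix an orthonormal basis $(g_j)$ of smooth functions, and let $\Pi$ project onto its first $k$ elements. By tightness, we can choose $k$ independently of $n$ so that $\mathbb E\min(1,\|(1-\Pi)\rho\bar\varphi\|)\le t^{-1/2}$. Then $Z'=\Pi(\rho\bar\varphi)+\xi$ satisfies $d_{TV}((Y,Z),(Y,Z'))\lesssim t^{-1/2}$.

Moreover, $(1-\Pi)Z'$ is independent of $(Y,\Pi Z')$. Writing $\approx$ for equality up to $O(t^{-1/2})$, we obtain from (2) and (3)
$$e(u\mid Z)\approx e(u_t\mid Z)\approx e(u_t\mid Z')=e(u_t\mid\Pi Z')\approx e(u\mid\Pi Z).$$

*Step 5: The limit.* The vector $\Pi Z$ is $(\varphi(\rho g_j))_{j\le k}$ plus an independent standard Gaussian vector. By Skorokhod's representation, we may assume that $u$ and the $\varphi(\rho g_j)$ converge almost surely on a common probability space. The joint law of the sample point and $\Pi Z$ then converges in total variation.

By (2), $e(u\mid\Pi Z)$ converges to the corresponding error under $\nu$. That error is at least $e(u\mid\mathcal F(U))$, because $\rho g_j\in C_c^\infty(U)$. Letting $t\to\infty$ completes the proof. ∎

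## Appendix D Proofs of Section 5

For a profile $\tau$, write $k_\tau^u(y)=\operatorname{Cov}(u,\varphi(y)\mid\mathcal Y^\tau)$. Itô's formula applied to the conditional law gives the standard identity of stochastic localisation: for profiles $\tau$ and $\sigma$,
$$\frac d{d\theta}\mathbb E\operatorname{Cov}(u,v\mid\mathcal Y^{\tau+\theta\sigma})=-\mathbb E\langle\sigma k^u_{\tau+\theta\sigma},k^v_{\tau+\theta\sigma}\rangle.\tag{12}$$

**Proof of Lemma 5.2.**

*Step 1: A first moment bound.* Choose a bounded, compactly supported $f\ge0$ such that $\varphi(f)\pm u$ are increasing. Put $G(y)=\operatorname{Cov}(\varphi(f),\varphi(y))\ge0$. All the conditional laws satisfy FKG, so $|k_\tau^u|\le k_\tau^{\varphi(f)}$. By (12) and FKG, the expected conditional covariance of two increasing functions decreases as the profile grows. Hence
$$\mathbb E|k_\tau^u(y)|\le G(y).$$
Translation invariance and Lemma 2.3(ii) give $\langle1,G\rangle\le2m^{-2}\int f$. So some integer $r\in[R,2R)$ satisfies $\langle1_{\mathbb A_r},G\rangle\lesssim1/R$.

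*Step 2: A fourth moment bound.* For $\tau\le t$, in the notation of Appendix C,
$$k_\tau^u(y)=\mathbb E[k_t^u(y)\mid\mathcal Y^\tau]+\operatorname{Cov}(u,\bar\varphi(y)\mid\mathcal Y^\tau).$$
By FKG, (1) and (d), $|k_t^u(y)|\le(K(Y)f)(y)\lesssim1$. By (11), with $\omega$ as in Lemma C.1,
$$|\bar\varphi(y)|\le|\langle C\delta_y,Y\rangle|+N_{\bar t}\,\|e^{-\omega}C\delta_y\|_*\|e^\omega CY\|_* .$$
The first term has $L^4$-norm $O(\sqrt t)$, by Lemma 2.3(ii) and (d). The second has $L^4$-norm $O(t)$, by Corollary 3.2(ii), (d) and Lemma C.1. Since $|u|\le1$, it follows that $\|k_\tau^u(y)\|_{L^4}\lesssim t$.

*Step 3: Conclusion.* Hölder's inequality gives $\mathbb Ek_\tau^u(y)^2\lesssim t^{4/3}G(y)^{2/3}$. Integrate (12) over $\theta\in[0,t]$, with $v=u$, $\tau=t1_S$ and $\sigma=1_{\mathbb A_r\setminus S}$. As $\mathbb A_r$ has area $O(R)$, the decrease in prediction error is at most a multiple of
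$$t^{7/3}\langle1_{\mathbb A_r},G^{2/3}\rangle\lesssim t^{7/3}R^{1/3}\langle1_{\mathbb A_r},G\rangle^{2/3}\lesssim t^{7/3}R^{-1/3}.\qquad∎$$

**Proof of Corollary 5.4.** The law $\nu$ inherits reflection invariance and reflection positivity from the lattice. By Lemma 2.3(i) it also inherits translation invariance, and translations act strongly continuously on $L^2(\nu)$.

For $w\in L^2(\mathcal G)$ and $a>0$, the variable $\mathsf T_aw$ is $\mathcal F(\{x_1>0\})$-measurable. Letting $a\downarrow0$ in reflection positivity gives $\mathbb E[(\Theta w)w]\ge0$. Thus $\Theta$ is a positive unitary involution of $L^2(\mathcal G)$, and hence the identity there.

Theorem 5.3 for the half-plane now gives
$$\mathbb E[(\Theta u)v]=\mathbb E[\mathbb E_0\Theta u\,\mathbb E_0v]=\mathbb E[\mathbb E_0u\,\mathbb E_0v].$$
The image of $\mathbb E_0$ on $L^2(\mathcal F(\{x_1>0\}))$ is dense in $L^2(\mathcal G)$, since $\mathbb E_0\mathsf T_aw\to w$.

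Finally, by the Markov property, $\mathsf T_a(u-\mathbb E_0u)$ is orthogonal to $L^2(\mathcal F(\{x_1<a\}))$, which contains $L^2(\mathcal G)$. So $\mathbb E_0\mathsf T_au=\mathbb E_0\mathsf T_a\mathbb E_0u$, which identifies the semigroup. The operator $\mathbb E_0\mathsf T_a$ preserves positivity and constants. ∎

## References

Albeverio, S. and Høegh-Krohn, R. (1979). Uniqueness and the global Markov property for Euclidean fields. The case of trigonometric interactions. *Comm. Math. Phys.*, 68:95–128.

Albeverio, S., Høegh-Krohn, R., and Zegarlinski, B. (1989). Uniqueness and global Markov property for Euclidean fields: the case of general polynomial interactions. *Comm. Math. Phys.*, 123:377–424.

Barashkov, N. and Gunaratnam, T. S. (2025). The Markov property for $\varphi^4_3$ on the cylinder. arXiv:2506.21466.

Bauerschmidt, R. and Bodineau, T. (2021). Log-Sobolev inequality for the continuum sine-Gordon model. *Comm. Pure Appl. Math.*, 74:2064–2113.

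Bauerschmidt, R. and Hofstetter, M. (2022). Maximum and coupling of the sine-Gordon field. *Ann. Probab.*, 50:455–508.

Benfatto, G., Gallavotti, G., and Nicolò, F. (1982). On the massive sine-Gordon equation in the first few regions of collapse. *Comm. Math. Phys.*, 83:387–410.

Boeken, P. and Mooij, J. M. (2026). Causal graphs, Markov properties and do-calculus for stochastic differential equations. arXiv preprint.

Bonnefont, B., Rajamäki, H., and Vargas, V. (2026). Probabilistic ultraviolet renormalization of the two-dimensional sine-Gordon model. arXiv:2610.32927.

Dimock, J. and Hurd, T. R. (2000). Sine-Gordon revisited. *Ann. Henri Poincaré*, 1:499–541.

El Alaoui, A. and Montanari, A. (2022). An information-theoretic view of stochastic localization. *IEEE Trans. Inform. Theory*, 68:7423–7426.

Eldan, R. (2013). Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.*, 23:532–569.

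Föllmer, H. (1980). On the global Markov property. In *Quantum Fields – Algebras, Processes*. Springer.

Fortuin, C. M., Kasteleyn, P. W., and Ginibre, J. (1971). Correlation inequalities on some partially ordered sets. *Comm. Math. Phys.*, 22:89–103.

Fröhlich, J. and Park, Y. M. (1978). Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems. *Comm. Math. Phys.*, 59:235–266.

Fröhlich, J. and Seiler, E. (1976). The massive Thirring-Schwinger model (QED₂): convergence of perturbation theory and particle structure. *Helv. Phys. Acta*, 49:889–924.

Goldstein, S. (1980). Remarks on the global Markov property. *Comm. Math. Phys.*, 74:223–234.

Gubinelli, M. and Meyer, S.-J. (2024). The FBSDE approach to sine-Gordon up to $6\pi$. arXiv:2401.13648.

Kessler, C. (1985). Examples of extremal lattice fields without the global Markov property. *Publ. Res. Inst. Math. Sci.*, 21:877–888.

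Lauritzen, S. (2024). Total variation convergence preserves conditional independence. *Statist. Probab. Lett.*, 214:110200.

Nelson, E. (1973a). Construction of quantum fields from Markoff fields. *J. Funct. Anal.*, 12:97–112.

Nelson, E. (1973b). The free Markoff field. *J. Funct. Anal.*, 12:211–227.

Newman, C. M. (1973). The construction of stationary two-dimensional Markoff fields with an application to quantum field theory. *J. Funct. Anal.*, 14:44–61.

Nicolò, F., Renn, J., and Steinmann, A. (1986). On the massive sine-Gordon equation in all regions of collapse. *Comm. Math. Phys.*, 105:291–326.

Pelaič, J. (2025). The subcritical finite-volume massive sine-Gordon model. arXiv:2508.13778.

Preston, C. J. (1974). A generalization of the FKG inequalities. *Comm. Math. Phys.*, 36:233–241.

Radu, A. F. (2026). Log-Sobolev inequality for the sine-Gordon model in the subcritical regime. arXiv:2611.01403.

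Rozanov, Yu. A. (1982). *Markov Random Fields*. Springer.
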